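\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{SAC}{Strong Atiyah conjecture}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kr}{Kr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
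\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Strong Atiyah conjecture for virtually poly-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an extension with virtually poly-free quotient satisfies the Strong Atiyah conjecture as soon as the preimages of the finite subgroups do. It follows that the conjecture holds for all virtually poly-free groups, and hence for all virtually special groups, with no cocompactness or finiteness assumption.
\end{abstract}
\maketitle

\section{Introduction}

Atiyah asked in \cite{At} which real numbers occur as $L^2$-Betti numbers. Irrational values do occur \cite{Au}, but for groups with bounded torsion the expected answer is the following. Throughout, $K$ is a subfield of $\BC$ closed under complex conjugation, and $\lcm G$ is the least common multiple of the orders of the finite subgroups of $G$.

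\begin{SAC}
If $\lcm G<\infty$, then every matrix $A$ over $KG$ satisfies
\[ \lcm G\cdot\dim_G(\ker A)\in\BZ . \]
\end{SAC}

Here $A$ acts on a power of $\ell^2(G)$ and $\dim_G$ is the von Neumann dimension. We regard the conjecture as true if $\lcm G=\infty$.

Linnell \cite{Li} proved the conjecture for his class $\mathcal C$, which is built from free groups by directed unions and extensions with elementary amenable quotient. His argument shows that an extension with elementary amenable quotient satisfies the conjecture if the preimages of the finite subgroups do \cite[Section 3]{Sck}. The conjecture is also known for residually torsion-free elementary amenable groups \cite{Sck,Ja} and for locally indicable groups \cite{JL}.

Finite extensions remain a basic difficulty; see \cite{FN,JKS} for recent discussions. Building on work of Linnell and Schick \cite{LS}, Schreve \cite{Sch} lifted the conjecture from $H$ to its elementary amenable extensions under three conditions: $H$ has a finite classifying space, $H$ is good in the sense of Serre, and $H$ has the \emph{factorization property}, meaning that its maps to finite groups factor through torsion-free elementary amenable groups. He deduced the conjecture for virtually cocompact special groups, and his criterion has since been applied to all Coxeter groups \cite[Corollary A.4]{HMV}. By a different method, S\'anchez-Peralta \cite{SP} proved the conjecture for the class $\cT_{\mathcal{VLI}}$, built from finite groups by directed unions and by graphs of groups whose fundamental group is virtually locally indicable.

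The first method needs the torsion of $G$ to be accurately reflected in an amenable quotient. The second needs $G$ itself, and not only a finite index subgroup, to act on a tree. Both requirements can fail for an index two extension of a subgroup of a product of two free groups. In this paper we give a method which needs neither.

\begin{Definition}
Let $\cF$ be the smallest class of groups which contains the finite groups and the free groups, and is closed under subgroups, extensions and directed unions.
\end{Definition}

A group is \emph{poly-free} if it has a finite subnormal series with free factors. The class $\cF$ contains the virtually poly-free groups, the elementary amenable groups (by \cite{Ch}), and Linnell's class $\mathcal C$.

\begin{Theorem}\label{main}
Let $1\to N\to G\to Q\to 1$ be exact, with $Q\in\cF$. If the preimage of every finite subgroup of $Q$ satisfies the Strong Atiyah conjecture, then so does $G$.
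\end{Theorem}

The case $N=1$ removes cocompactness from Schreve's theorem on special groups.

\begin{Theorem}\label{special}
The Strong Atiyah conjecture holds over $\BC$ for every group in $\cF$. In particular, it holds for all virtually poly-free groups, all virtually special groups, and all their subgroups.
\end{Theorem}

Thus a group in $\cF$ needs none of the three conditions above. For other groups, we can replace ``elementary amenable'' by ``in $\cF$'' in both places where it occurs in \cite[Theorem 1.1]{Sch}.

\begin{Theorem}\label{good}
Let $1\to H\to G\to Q\to1$ be exact, with $Q\in\cF$. Assume that $H$ is good, has a finite classifying space and satisfies the Strong Atiyah conjecture, and that every map from $H$ to a finite group factors through a torsion-free group in $\cF$. Then the conjecture holds for $G$.
\end{Theorem}

We do not settle the conjecture for finite extensions of arbitrary locally indicable groups.

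Section 2 reduces Theorem \ref{main} to quotients inside $F\wr S_n$ with $F$ free, and Section 3 proves two lemmas on quiver representations. The proof of Theorem \ref{main} occupies Sections 4 and 5. Theorems \ref{special} and \ref{good} are deduced in Section 6. Section 7 describes a torsion-free virtually special group which the earlier methods do not reach.

\section{The lifting property}

We first recall some facts from \cite[Chapters 6 and 8]{Lu}. Let $\cU(S)$ be the algebra of operators affiliated to the von Neumann algebra of a group $S$. It is $*$-regular, as are its matrix rings. Its finitely generated projective left modules form an abelian category $\cM(S)$, on which $\dim_S$ is additive and vanishes only at $0$. Induction to a larger group is exact and preserves dimension. Restriction to a subgroup of finite index multiplies dimension by the index.

Call $S$ \emph{$m$-integral} if $\dim_S\ker A\in\frac1m\BZ$ for all matrices $A$ over $KS$. One may equally use cokernels. This property passes to subgroups and directed unions. A group with an $m$-integral subgroup of index $e$ is $em$-integral.

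\begin{Definition}
A group $Q$ has the \emph{lifting property} if the following holds for every homomorphism $\pi\colon G\to Q$ and every $m\geq1$: if $\pi^{-1}(P)$ is $m$-integral for all finite $P\le Q$, then $G$ is $m$-integral.
\end{Definition}

Write $Q\wr S_n=Q^n\rtimes S_n$. The use of wreath products to absorb finite extensions is borrowed from work on the Farrell--Jones conjecture; see for example \cite{BLRR}.

\begin{Lemma}\label{closure}
The class of groups $Q$ such that $Q\wr S_n$ has the lifting property for all $n$ contains the finite groups, and is closed under subgroups, directed unions and extensions.
\end{Lemma}

\begin{proof}
Finite groups have the lifting property. The property passes to subgroups because $\pi$ need not be onto, and to directed unions because a matrix involves only finitely many group elements. This proves everything except closure under extensions.

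Applying the definition twice shows that a group has the lifting property if it maps to a group with the property, and the preimages of all finite subgroups have the property. Now let $1\to Q'\to Q\to Q''\to 1$ be exact with $Q'$ and $Q''$ in the class, and consider $Q\wr S_n\to Q''\wr S_n$. The preimage of a finite subgroup $P$ has normal subgroup $(Q')^n$ with quotient $P$. By the Kaloujnine--Krasner theorem it embeds in $Q'\wr S_{n|P|}$, so it has the lifting property.
\end{proof}

Let $\cR(S)$ be the smallest $*$-regular subring of $\cU(S)$ containing $KS$. It is obtained from $KS$ by repeatedly adjoining relative (Moore--Penrose) inverses, so $\cR(S')\subset\cR(S)$ when $S'\le S$. The next lemma is known (compare \cite[Section 6]{Ja} and \cite[Section 2]{SP}), and we include a short proof.

\begin{Lemma}\label{regular}
If $S$ is $m$-integral, then the kernel of any matrix over $\cR(S)$ has dimension in $\frac1m\BZ$, and $\cR(S)$ is semisimple Artinian.
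\end{Lemma}

\begin{proof}
Call a submodule of $\cU(S)^a$ \emph{definable} if it is a coordinate projection of the kernel of a matrix over $KS$. Its dimension is the difference of the dimensions of two such kernels, so it lies in $\frac1m\BZ$. Definable submodules are closed under products, intersections, sums, and images and preimages under matrices over $KS$. They are also closed under orthogonal complements, since $(\ker A)^\perp=\im A^*$ and $(LA)^\perp=\{y: yA^*\in L^\perp\}$.

Hence the elements $u\in\cU(S)$ with definable graph $\{(x,xu)\}$ form a $*$-subring containing $KS$. The relative inverse of $u$ has graph
\[ \{(xu+y,x): x\in(\ker u)^\perp,\ y\in(\im u)^\perp\}, \]
so this subring contains $\cR(S)$. Kernels of matrices over $\cR(S)$ are therefore definable. Finally, $\cR(S)$ is a regular ring in which a set of nonzero orthogonal idempotents has at most $m$ members, so it is semisimple Artinian.
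\end{proof}

\section{Kronecker representations}

Let $F$ be free on $x_1,\dots,x_r$, and put $x_0=1$. All actions on categories will be strict.

\begin{Definition}
Let $F$ act on an additive category $\cA$. An object $M$ of $\Kr(\cA)$ consists of objects $M_1,M_0$ of $\cA$ and maps $d_\alpha\colon M_1\to x_\alpha M_0$ for $0\le\alpha\le r$. Morphisms are pairs of maps commuting with the $d_\alpha$.
\end{Definition}

Suppose $\cA$ is abelian. A \emph{length} on $\cA$ is an $F$-invariant function $\ell\geq 0$ on objects which is additive on short exact sequences. It is \emph{discrete} if its values lie in a cyclic subgroup of $\mathbb R$. Objects of length zero are \emph{null}; they need not be zero. We give $\cM(S)$ the trivial action and the length $\dim_S$. For rational $\rho>0$ and $M\in\Kr(\cA)$, put $\chi_\rho(M)=\rho\,\ell(M_0)-\ell(M_1)$ and
\[ \kappa_\rho(M)=\sup_{M'\subset M}\bigl(-\chi_\rho(M')\bigr),\qquad
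\gamma_\rho(M)=\sup_{M'\subset M}\chi_\rho(M/M')=\kappa_\rho(M)+\chi_\rho(M). \]
Both are nonnegative and Lipschitz in $\rho$. The first is nonincreasing and the second is nondecreasing. It follows that if $\kappa_\rho(M)=\gamma_\rho(M)=0$, then for all $\sigma$
\begin{equation}\label{linear}
\kappa_\sigma(M)=\max(\rho-\sigma,0)\,\ell(M_0),\qquad \gamma_\sigma(M)=\max(\sigma-\rho,0)\,\ell(M_0).
\end{equation}
If $\kappa$ and $\gamma$ both vanish at two values of $\rho$, then $M_0$ and $M_1$ are null.

These numbers have an analytic meaning. Let $\Phi$ be the free group on symbols $y_{\alpha ab}$, where $0\le\alpha\le r$ and $a,b\geq1$. For $W\in\Kr(\cM(S))$ let $\widetilde W_i=\cU(S\times\Phi)\otimes_{\cU(S)}W_i$. For $\rho=p/q$ in lowest terms, define $\partial_\rho\colon\widetilde W_1^{\,q}\to\widetilde W_0^{\,p}$ by taking its component from the $a$th summand to the $b$th to be
\begin{equation}\label{diff}
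u\otimes\xi\longmapsto\sum_\alpha uy_{\alpha ab}\otimes d_\alpha\xi .
\end{equation}
For trivial $S$, the next lemma amounts to the Fortin--Reutenauer formula for noncommutative rank \cite{FR} combined with Linnell's theorem on free groups \cite{Li}.

\begin{Lemma}\label{tree}
We have $\dim\ker\partial_\rho=q\,\kappa_\rho(W)$ and $\dim\coker\partial_\rho=q\,\gamma_\rho(W)$.
\end{Lemma}

\begin{proof}
By additivity it suffices to treat the kernel. Restricting $\partial_\rho$ to subrepresentations gives $\dim\ker\partial_\rho\geq q\kappa_\rho(W)$.

For the converse, clear denominators by precomposing all the $d_\alpha$ with one automorphism of $W_1$. We may then regard $W_0,W_1$ as Hilbert $S$-modules and the $d_\alpha$ as bounded operators. Consider the graph with sources $(g,a)\in\Phi\times\{1,\dots,q\}$, sinks $(g,b)\in\Phi\times\{1,\dots,p\}$, and an edge of type $\alpha$ from $(g,a)$ to $(gy_{\alpha ab},b)$. It is a forest, since a path without backtracking spells a reduced word. The operator $\partial_\rho$ takes square-summable $W_1$-valued functions on the sources to $W_0$-valued functions on the sinks, by applying $d_\alpha$ along each edge of type $\alpha$ and summing.

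Let $W_1'$ be the closed span of all values of all $z\in\ker\partial_\rho$, and let $W_0'$ be the closed span of the $d_\alpha W_1'$. Take such a $z$ and an edge $e\to v$ of type $\alpha$. Delete this edge, and let $z'$ be the restriction of $z$ to the component of $v$. Then $\partial_\rho z'$ is supported at $v$, with value $-d_\alpha z(e)$. Each source has an edge of each type to each $\Phi$-orbit of sinks. By $\Phi$-invariance, the operator $\partial_\rho$ of $W'$ therefore has dense image. Its kernel is the same as for $W$, so $\dim\ker\partial_\rho=-q\chi_\rho(W')\le q\kappa_\rho(W)$.
\end{proof}

The second lemma lets us move the conditions $\kappa_\rho=0$ and $\gamma_\rho=0$ from one category to another. Its proof degenerates a representation to an infinite cyclic cover of the quiver, and repeats. This is modelled on Weist's iterated localization for quiver moduli \cite{We} and on Langton's semistable reduction \cite{La}.

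\begin{Lemma}\label{hall}
Let $\cA$ be abelian with a discrete length, let $M\in\Kr(\cA)$, and let $\Psi\colon\cA\to\cM(S)$ be an additive functor with $\Psi\circ f=\Psi$ for all $f\in F$.
\begin{enumerate}[(a)]
\item Let $\Psi$ be left exact. Assume either that $\Psi$ kills null objects, or that $\cA$ is Noetherian and $M_0,M_1$ have no nonzero null subobjects. If $\kappa_\rho(M)=0$, then $\kappa_\rho(\Psi M)=0$.
\item Let $\Psi$ be right exact. Assume either that $\Psi$ kills null objects, or that $\cA$ is Artinian and $M_0,M_1$ have no nonzero null quotients. If $\gamma_\rho(M)=0$, then $\gamma_\rho(\Psi M)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use only that the target of $\Psi$ is abelian and has a length, so (b) is (a) for the opposite categories, with the labels $x_\alpha$ inverted. Call an object \emph{pure} if it has no nonzero null subobject, and call the second alternative in (a) the pure case.

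We prove a statement about more general quivers. Let $Y$ be a finite quiver whose vertices are divided into sources and sinks. Suppose each arrow $\beta\colon e\to v$ runs from a source to a sink and has a label $f_\beta\in F$. A representation $M$ of $Y$ has objects $M_c$ and maps $d_\beta\colon M_e\to f_\beta M_v$. Put
\[ \chi(M)=\sum_{\text{sinks }v}\ell(M_v)-\sum_{\text{sources }e}\ell(M_e), \]
and say that $M$ satisfies \emph{Hall's condition} if $\chi(M')\geq0$ for all subrepresentations $M'$. We claim that if $M$ satisfies Hall's condition, and in the pure case all $M_c$ are pure, then $\chi(W)\geq 0$ for every subrepresentation $W\subset\Psi M$.

The claim implies (a). Write $\rho=p/q$, take $q$ copies of $M_1$ and $p$ copies of $M_0$, and join each of the former to each of the latter by all the $d_\alpha$. Given a subrepresentation, the sum of its source objects and the intersection of its sink objects form a subrepresentation of $M$. So $\kappa_\rho(M)=0$ gives Hall's condition. Duplicating a subrepresentation $W\subset\Psi M$ in the same way, we get $q\chi_\rho(W)\geq0$.

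To prove the claim, first delete every vertex $c$ at which $M_c$ is null; there $\Psi M_c=0$. Hall's condition survives, because a subrepresentation extends by $0$ at the deleted sources and by $M_v$ at the deleted sinks. The number of vertices is now bounded in terms of the total length $\sum\ell(M_c)$. Fixing the total length, we use downward induction on the number of vertices, and then upward induction on the number of arrows.

\emph{Suppose $Y$ is a forest.} Replacing each $M_c$ by a translate, we may assume that all labels are trivial. Let $Z$ be the kernel of $\partial=\sum d_\beta\colon\bigoplus M_e\to\bigoplus M_v$. Let $M'_e$ be the projection of $Z$ to $M_e$, and let $M'_v=\sum_{\beta\colon e\to v}d_\beta M'_e$. For an arrow $\beta\colon e\to v$, project $Z$ to the sources in the component of $v$ in $Y-\beta$ and apply $\partial$. The image is $d_\beta M'_e\subset M_v$. Thus $\partial$ is onto for $M'$, and $\chi(M')=-\ell(Z)$. So $Z$ is null, and $\Psi Z=0$ in both cases. Then $\Psi\partial$ is injective, and restricting it to $W$ gives $\chi(W)\geq0$.

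\emph{Suppose an arrow $\beta_0\colon e_0\to v_0$ lies on a cycle of the underlying graph.} Put $\epsilon(\beta_0)=1$, and $\epsilon(\beta)=0$ for the other arrows. Consider families $P$ of increasing filtrations $(P^i_c)_{i\in\BZ}$ of the $M_c$ such that
\[ P^i_c=0\ \ (i\ll0),\qquad P^i_c=M_c\ \ (i\geq0),\qquad d_\beta P^i_e\subset f_\beta P_v^{i+\epsilon(\beta)}. \]
Put $w(P)=\sum_{i<0}\chi(P^i)$. If we replace $P^i_{v_0}$ by $P^{i+1}_{v_0}$, then $P^i$ becomes a subrepresentation. Hence $\chi(P^i)\geq\ell(P^i_{v_0})-\ell(P^{i+1}_{v_0})$, and so $w(P)\geq-\ell(M_{v_0})$. As $\ell$ is discrete, we can choose $P$ minimizing $w$. In the pure case, enlarge each $P^i_c$ to the largest subobject of $M_c$ containing it with null quotient. This preserves the displayed conditions and the value of $w$, and makes every $P^i_c/P^{i-1}_c$ pure.

The objects $\overline M_{(c,i)}=P^i_c/P^{i-1}_c$ form a finitely supported representation of the quiver with vertices $(c,i)$ and arrows $(e,i)\to(v,i+\epsilon(\beta))$. A subrepresentation $\overline R$ is given by objects $P^{i-1}_c\subset R^i_c\subset P^i_c$. The family $P'^{\,i}=R^{i+1}$ again satisfies the displayed conditions, so
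\[ \chi(\overline R)=w(P')-w(P)\geq0 . \]
Thus $\overline M$ satisfies Hall's condition. Put $W^i_c=W_c\cap\Psi P^i_c$. By left exactness, the objects $W^i_c/W^{i-1}_c$ form a subrepresentation $\overline W\subset\Psi\overline M$, and $\chi(\overline W)=\chi(W)$.

Now $\overline M$ has the same total length as $M$. After deleting null vertices, it has at least one vertex over each vertex of $Y$. If it has exactly one over each, then it has fewer arrows than $Y$, since the cycle through $\beta_0$ does not lift. By induction $\chi(\overline W)\geq0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{closure}, the essential case is the following.

\begin{Theorem}\label{wreath}
If $F$ is a finitely generated free group, then $F\wr S_n$ has the lifting property.
\end{Theorem}

Here is the plan. We realize the cokernel of a matrix as the degree zero $L^2$-homology of a $G$-equivariant coefficient system on a product of $n$ trees. The Euler characteristic of such a system is a sum of contributions from stabilizers, so it has the right denominator. To isolate a single Betti number we must truncate the system. For this we construct a t-structure for which $L^2$-homology is exact. The construction treats one tree at a time, and so applies only to the subgroup of $G$ which does not permute the trees. However, the resulting heart has a description which is symmetric in the trees, and this makes the truncation $G$-equivariant.

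For this section and the next, fix $\pi\colon G\to F\wr S_n$ such that the preimages of finite subgroups are $m$-integral. Put
\[ N=\ker\pi,\qquad H=\pi^{-1}(F^n),\qquad E=\cR(N). \]
The ring $E$ is semisimple by Lemma \ref{regular}, and it is normalized by $G$. For $N\le S\le G$ let $ES=\bigoplus_{s\in S/N}Es\subset\cR(S)$. For a finitely presented $ES$-module $L$, write $\dim_SL$ for the dimension of $\cU(S)\otimes_{ES}L$. If $N\le S'\le S$ and $[S:S']$ is finite, then $\cU(S)=\cU(S')\otimes_{ES'}ES$, so $\dim_{S'}L=[S:S']\dim_SL$.

Let $V=F\times\{0,1\}$, with an arrow of type $\alpha$ from $(f,1)$ to $(fx_\alpha,0)$ for $0\le\alpha\le r$. For $0\le k\le n$, the group $H$ acts through $\pi$ on $V^k\times F^{n-k}$ by left multiplication, with all stabilizers equal to $N$.

\begin{Definition}
An object of $\cB_k$ is an $EH$-module $X=\bigoplus X_v$, graded by $v\in V^k\times F^{n-k}$, with commuting $EH$-linear operators $d_{i,\alpha}$ for $1\le i\le k$ and $0\le\alpha\le r$, such that:
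\begin{enumerate}[(i)]
\item each $X_v$ is a finitely generated $E$-module, $hX_v=X_{hv}$, and $X_v=0$ outside finitely many $H$-orbits;
\item $d_{i,\alpha}$ moves the $i$th coordinate of the degree along the outgoing arrow of type $\alpha$, and is zero on $X_v$ if there is no such arrow.
\end{enumerate}
Morphisms preserve all this structure. The category $\cB_k$ is abelian, and we put $\cD_k=D^b(\cB_k)$.

The whole group $G$ acts on $V^n$ and on $\{1,\dots,n\}$. Define $\cB^G$ in the same way as $\cB_n$, using $EG$-modules with $gX_v=X_{gv}$ and $gd_{i,\alpha}g^{-1}=d_{g(i),\alpha}$.
\end{Definition}

Let $F$ act on $\cB_{k-1}$ by $(fX)_v=X_{vf}$, where $f$ multiplies the $k$th coordinate on the right. Then $\cB_k=\Kr(\cB_{k-1})$.

We next define weighted $L^2$-Betti numbers. Let $\nu\in\BQ_{>0}^k$, with $\nu_i=p_i/q_i$ in lowest terms. For $X\in\cB_k$ and $s\in\{0,1\}^k$, let $X_s$ be the sum of those $X_v$ for which the $\{0,1\}$-coordinates of $v$ are $s$. This is a finite sum of modules $EH\otimes_EX_v$, so it is finitely generated projective. Place
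\[ \bigl(\cU(H\times\Phi^k)\otimes_{EH}X_s\bigr)\otimes\bigotimes_{s_i=1}\BC^{q_i}\otimes\bigotimes_{s_i=0}\BC^{p_i} \]
in cohomological degree $-|s|=-\sum s_i$. Formula \eqref{diff}, applied with the $d_{i,\alpha}$ and the $i$th copy of $\Phi$, defines commuting differentials $\partial_1,\dots,\partial_k$. The total complex is an exact functor of $X$. It therefore gives cohomological functors $h^j_\nu\colon\cD_k\to\cM(H\times\Phi^k)$. Put
\[ b^j_\nu(X)=\frac{\dim h^j_\nu(X)}{q_1\cdots q_k},\qquad \chi_\nu(X)=\sum_j(-1)^jb^j_\nu(X). \]
On $\cD_{k-1}$ these functors are unchanged by the action of $F$, which only regrades. For $X\in\cB_k$ we have
\begin{equation}\label{euler}
\chi_\nu(X)=\sum_s(-1)^{|s|}\dim_H(X_s)\prod_{s_i=0}\nu_i .
\end{equation}
So for every $X\in\cD_k$, the function $\chi_\nu(X)$ is a polynomial of degree at most one in each $\nu_i$. Its coefficients lie in $\frac1m\BZ$ by Lemma \ref{regular}. We apply all these invariants to $D^b(\cB^G)$ by restricting to $H$, and we write $\one=(1,\dots,1)$.

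\begin{Lemma}\label{integral}
If $X\in D^b(\cB^G)$, then $\chi_\one(X)\in\frac{[G:H]}m\BZ$.
\end{Lemma}

\begin{proof}
We may assume $X\in\cB^G$. The stabilizer $G_v$ of $v\in V^n$ is the preimage of a finite group, and $G_v\cap H=N$. The orbit $Gv$ splits into $[G:H]/[G_v:N]$ orbits of $H$. Each contributes $\pm\dim_NX_v=\pm[G_v:N]\dim_{G_v}X_v$ to \eqref{euler}, all with the same sign. Since $EG_v$ is an Artinian subring of $\cR(G_v)$, Lemma \ref{regular} gives $\dim_{G_v}X_v\in\frac1m\BZ$.
\end{proof}

\begin{Lemma}\label{realize}
For every finitely presented $EG$-module $L$ there is $X\in\cB^G$ with $b^0_\one(X)=[G:H]\dim_GL$.
\end{Lemma}

\begin{proof}
Put $d_i=\sum_\alpha d_{i,\alpha}$. For $X\in\cB_n$, let $H_0(X)$ be the quotient of $X_{(0,\dots,0)}$ by the images of the $d_i$ in it. We first show that $b^0_\one(X)=\dim_HH_0(X)$.

Write $y_\alpha=y_{\alpha11}$ and $\cU=\cU(H\times\Phi^n)$. Let $\theta\colon F^n\to\Phi^n$ send $x_\alpha$ to $y_0^{-1}y_\alpha$ in each coordinate. The embedding $h\mapsto(h,\theta\pi(h))$ is the identity on $N$. It gives $\cU$ a second right $EH$-module structure, whose tensor product we denote by $\otimes'$. There is an isomorphism
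\[ \cU\otimes_{EH}X\to\cU\otimes'_{EH}X,\qquad u\otimes\xi\mapsto u\,\theta(f)^{-1}\otimes'\xi, \]
where $\xi\in X_v$ and $f\in F^n$ is the group part of $v$. Since $y_\alpha\theta(x_\alpha)^{-1}=y_0$, it sends $\partial_i(u\otimes\xi)$ to $uy_0\theta(f)^{-1}\otimes'd_i\xi$, with $y_0$ in the $i$th copy of $\Phi$. Hence $h^0_\one(X)\cong\cU\otimes'_{EH}H_0(X)$, which has dimension $\dim_HH_0(X)$.

It remains to find $X\in\cB^G$ with $H_0(X)\cong L$. Let $B$ be a ball in the Cayley tree of $F$, and let $Y$ be its cellular chain complex over $K$. Give the vertex $f$ degree $(f,0)$, and give the edge from $f$ to $fx_\alpha$ degree $(f,1)$. Let the operator of type $0$ send this edge to $-f$, let the operator of type $\alpha$ send it to $fx_\alpha$, and let the others kill it. The sum of these operators is the boundary map, with cokernel $K$.

Write $L$ as a quotient of $(EG)^b$ by finitely many relations. Put $X'=(EG)^b\otimes_KY^{\otimes n}$. Give $gE^b\otimes(Y^{\otimes n})_v$ degree $gv$, and let $d_{i,\alpha}$ act on it through the tensor factor numbered $g^{-1}(i)$. Then $X'\in\cB^G$ and $H_0(X')=(EG)^b$. Let $o\in V^n$ have all coordinates $(1,0)$. If $B$ is large, each relation $\sum_gg\xi_g$, with $\xi_g\in E^b$, lifts to the element $\sum_gg\xi_g\otimes g^{-1}o$ of $X'_o$. These lifts are killed by all $d_{i,\alpha}$, so the $EG$-submodule they generate is a subobject. Let $X$ be the quotient.
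\end{proof}

For weights, $\mu\le\nu$ and $\mu<\nu$ mean that the inequality holds in every coordinate. A statement holds \emph{near $\mu^+$} if, for some $\mu'>\mu$, it holds for all rational $\nu$ with $\mu\le\nu\le\mu'$. It holds \emph{near $\mu^-$} if, for some $\mu'<\mu$, it holds for all rational $\nu$ with $\mu'\le\nu\le\mu$. Define full subcategories
\[ \cA_k(\mu^\pm)=\{X\in\cD_k:\ \text{near }\mu^\pm,\ h^j_\nu(X)=0\text{ for all }j\neq0\}. \]
The main work is the following lemma, whose proof we postpone to Section 5.

\begin{Lemma}\label{heart}
For all $0\le k\le n$ and $\mu\in\BQ^k_{>0}$, the categories $\cA_k(\mu^+)$ and $\cA_k(\mu^-)$ are hearts of bounded t-structures on $\cD_k$. The first is Noetherian and the second is Artinian.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{wreath}]
Let $L$ be the cokernel over $EG$ of a matrix with entries in $KG$, and take $X$ as in Lemma \ref{realize}. Give $\cD_n$ the t-structure with heart $\cA_n(\one^+)$.

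Restriction $\Res\colon\cB^G\to\cB_n$ has the exact left adjoint $\Ind=EG\otimes_{EH}-$, and $\Res\Ind Y=\bigoplus_{g\in G/H}g\otimes Y$. Conjugation by $g$, together with the corresponding permutation of the factors of $\Phi^n$, shows that $b^j_{g\nu}(g\otimes Y)=b^j_\nu(Y)$, where $g$ permutes the coordinates of $\nu$. So $\Res\Ind$ preserves $\cA_n(\one^+)$, and is t-exact.

Let $Z=\Ind\Res X$. The map $\xi\mapsto[G:H]^{-1}\sum_{g\in G/H} g\otimes g^{-1}\xi$ splits the natural map $Z\to X$, so $X$ is the image of an idempotent $e$ of $Z$. Consider the triangle
\[ Z^-=\Ind\tau^{<0}\Res X\longrightarrow Z\longrightarrow Z^+=\Ind\tau^{\geq0}\Res X . \]
By adjunction and t-exactness, $\Hom(Z^-,Z^+[i])=0$ for $i\le0$. Hence $e$ lifts to a unique endomorphism of $Z^-$, which is again idempotent. Idempotents split in the bounded derived category of an abelian category \cite{BS}. Let $X^-\in D^b(\cB^G)$ be the image of this one.

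The restriction of $Z^-$ is built from objects of the heart placed in negative degrees, and that of $Z^+$ from objects placed in nonnegative degrees. Thus $h^j_\one(Z^-)\to h^j_\one(Z)$ is an isomorphism for $j<0$, and $h^j_\one(Z^-)=0$ for $j\geq0$. The same then holds for $X^-$ and $X$. As $h^j_\one(X)=0$ for $j>0$, we get
\[ [G:H]\dim_GL=b^0_\one(X)=\chi_\one(X)-\chi_\one(X^-). \]
By Lemma \ref{integral}, $\dim_GL\in\frac1m\BZ$.
\end{proof}

\begin{Corollary}\label{lifting}
Every group in $\cF$ has the lifting property.
\end{Corollary}

\begin{proof}
Free groups are directed unions of finitely generated free groups. Now combine Theorem \ref{wreath} with Lemma \ref{closure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $m=\lcm G$ is finite. For every $S\le G$ the number $\lcm S$ divides $m$, so the preimages of finite subgroups are $m$-integral. By Corollary \ref{lifting}, so is $G$.
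\end{proof}

\section{Proof of Lemma \ref{heart}}

We pass from $k-1$ to $k$ by a tilt. The model is the construction of t-structures and stability conditions on a product with a curve, due to Abramovich--Polishchuk \cite{AP} and Liu \cite{Liu}. In place of their ample line bundle, we compare the hearts at different weights. This is why the induction treats all weights and both chain conditions together.

We begin by varying one weight at a time. Fix $X\in\cD_k$, an index $i$, and the weights $\nu_l$ for $l\neq i$. The complex defining $h_\nu(X)$ is the cone of $\partial_i$. Taking cohomology first with respect to everything except $\partial_i$ gives representations $W^j\in\Kr(\cM(H\times\Phi^{k-1}))$ which do not depend on $\nu_i$. Divide their dimensions by $\prod_{l\ne i}q_l$. The long exact sequence of the cone and Lemma \ref{tree} give
\begin{equation}\label{cone}
b^j_\nu(X)=\gamma_{\nu_i}(W^j)+\kappa_{\nu_i}(W^{j+1}).
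\end{equation}
In particular $b^j_\nu(X)$ is continuous in each coordinate separately. For $i=k$, the representation $W^j$ is obtained by applying $h^j_{(\nu_1,\dots,\nu_{k-1})}$ to the components $X_1,X_0\in\cD_{k-1}$ of $X$.

Given $\mu$, define coefficients $c_I$, for $I\subset\{1,\dots,k\}$, by
\[ \chi_\nu(X)=\sum_Ic_I(X)\prod_{i\in I}(\nu_i-\mu_i). \]
They are additive in $X$, and take values in a discrete subgroup of $\BQ$.

\begin{Lemma}\label{weights}
Let $X\in\cD_k$.
\begin{enumerate}[(a)]
\item If all $h^j_\nu(X)$ vanish near $\mu^+$, or near $\mu^-$, then $X=0$.
\item If $X\in\cA_k(\mu^+)$, then $h^j_\nu(X)=0$ for all $j<0$ and $\nu\geq\mu$. If $X\in\cA_k(\mu^-)$, then $h^j_\nu(X)=0$ for all $j>0$ and $\nu\le\mu$.
\item Let $X\in\cA_k(\mu^+)$, and suppose $c_J(X)=0$ for all $J\subsetneq I$. If $\nu\geq\mu$ and $\nu_i=\mu_i$ for $i\notin I$, then $b^0_\nu(X)=c_I(X)\prod_{i\in I}(\nu_i-\mu_i)$. The same holds for $X\in\cA_k(\mu^-)$ and $\nu\le\mu$.
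\end{enumerate}
\end{Lemma}

\begin{proof}
(a) For $k=0$ this holds because a nonzero $E$-module has positive dimension. For $k>0$, use \eqref{cone} with $i=k$. Both $\kappa$ and $\gamma$ of each $W^j$ vanish at two weights, so $W^j=0$. By induction $X_1=X_0=0$.

(b) Suppose $b^j_\nu(X)=0$ for all $j<0$ as $\nu_i$ runs over an interval $[\mu_i,\mu_i']$. By \eqref{cone}, $W^j=0$ for $j<0$, and $\kappa_{\mu_i}(W^0)=0$. Since $\kappa$ is nonincreasing, the vanishing persists for all $\nu_i\geq\mu_i$. Apply this to each coordinate in turn. In the second case we get $W^j=0$ for $j>1$ and $\gamma_{\mu_i}(W^1)=0$, and we use that $\gamma$ is nondecreasing.

(c) Keep $\nu_i=\mu_i$ for $i\notin I$. Near $\mu^\pm$ the formula for $b^0_\nu$ holds and the other $b^j_\nu$ vanish. We extend these two statements one coordinate $i\in I$ at a time, holding the other coordinates in the range already treated. At $\nu_i=\mu_i$ all $b^j_\nu$ vanish, so $\kappa_{\mu_i}(W^j)=\gamma_{\mu_i}(W^j)=0$ for all $j$. By \eqref{linear} and \eqref{cone}, each $b^j_\nu$ is then linear in $\nu_i-\mu_i$ on either side of $\mu_i$. So both statements extend to the whole of the relevant side.
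\end{proof}

\begin{Lemma}\label{chain}
Suppose a bounded t-structure on $\cD_k$, with cohomology functors $H^j$, has heart contained in $\cA_k(\mu^\pm)$. Then $H^j(X)=0$ if and only if $h^j_\nu(X)=0$ near $\mu^\pm$. The heart equals $\cA_k(\mu^\pm)$, and is Noetherian for the sign $+$ and Artinian for the sign $-$.
\end{Lemma}

\begin{proof}
The truncation triangles give $h^j_\nu(X)\cong h^0_\nu(H^jX)$ near $\mu^\pm$. Together with Lemma \ref{weights}(a), this proves the first statement and identifies the heart.

Let $A_1\subset A_2\subset\cdots\subset A$ be a chain in $\cA_k(\mu^+)$. We show by induction on $|I|$ that $c_I(A_l)$ is eventually constant. Discard finitely many terms and divide by the first remaining one, so that $c_J(A_l)=0$ for all $l$ and all $J\subsetneq I$. Fix $\nu$ with $\nu_i>\mu_i$ for $i\in I$ and $\nu_i=\mu_i$ otherwise. By Lemma \ref{weights}(b), $h^0_\nu$ is left exact on the heart. So $b^0_\nu(A_l)$ is nondecreasing and bounded by $b^0_\nu(A)$. By Lemma \ref{weights}(c) it is a fixed nonzero multiple of $c_I(A_l)$, which therefore stabilizes. For large $l$ the polynomial $\chi_\nu(A_{l+1}/A_l)$ is thus zero, and $A_{l+1}=A_l$ by Lemma \ref{weights}(a).

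For a descending chain in $\cA_k(\mu^-)$, argue in the same way with the quotients $A_1/A_l$. Here $\nu_i<\mu_i$ for $i\in I$, and $h^0_\nu$ is right exact.
\end{proof}

The last preparation is a standard gluing statement.

\begin{Lemma}\label{glue}
Let $\cA$ be the heart of an $F$-invariant bounded t-structure on $\cD_{k-1}$. The objects $X\in\cD_k$ with $X_1,X_0\in\cA$ form the heart of a bounded t-structure, and this heart is equivalent to $\Kr(\cA)$.
\end{Lemma}

\begin{proof}
The functors $X\mapsto X_0$ and $X\mapsto X_1$ on $\cB_k$ have exact left adjoints $L_0$ and $L_1$. Here $L_0B$ has components $(0,B)$ and $L_1B$ has components $(B,\bigoplus_\alpha x_\alpha^{-1}B)$. There is a natural exact sequence
\[ 0\to\bigoplus_\alpha L_0x_\alpha^{-1}X_1\to L_1X_1\oplus L_0X_0\to X\to0 . \]
For $X,Y\in\cD_k$ it yields an exact sequence
\[ \bigoplus_\alpha\Hom(X_1,x_\alpha Y_0[-1])\to\Hom_{\cD_k}(X,Y)\to\Hom_{\Kr(\cD_{k-1})}(X,Y)\to0 . \]
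So the functor $\cD_k\to\Kr(\cD_{k-1})$ is full, and it is faithful on objects with components in $\cA$. Also $\Hom(X,Y)=0$ if the components of $X$ lie in degrees $\le0$ and those of $Y$ in degrees $\geq1$. The functor is essentially surjective, because finitely many maps out of $X_1$ can be represented by chain maps out of one complex quasi-isomorphic to $X_1$. Finally, truncating the components of $X$ gives a morphism $\tau^{\le0}X\to X$ in $\Kr(\cD_{k-1})$. Lift it to $\cD_k$. Its cone has components in degrees $\geq1$, which provides the truncation triangle.
\end{proof}

Recall the tilting theorem of Happel, Reiten and Smal\o{} \cite[Chapter I]{HRS}. If $(\cT,\cP)$ is a torsion pair in the heart of a bounded t-structure, with torsion class $\cT$, then the extension closure of $\cP$ and $\cT[-1]$ is again the heart of a bounded t-structure. In a Noetherian abelian category, any class closed under quotients and extensions is a torsion class. Dually, in an Artinian one, any class closed under subobjects and extensions is a torsion-free class.

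\begin{proof}[Proof of Lemma \ref{heart}]
For $k=0$ apply Lemma \ref{chain} to the standard t-structure. Assume the lemma for $k-1$, and abbreviate $\cA_{k-1}$ to $\cA$. These hearts are $F$-invariant. Write the given weight as $(\mu,\rho)$ with $\mu\in\BQ_{>0}^{k-1}$. On $\cA(\nu^\pm)$ we use the discrete length $b^0_\nu=\chi_\nu$. The functor $h^0_\nu$ is exact there, and kills null objects.

\emph{The sign $+$.} By Lemma \ref{glue}, the Noetherian category $\Kr(\cA(\mu^+))$ is a heart in $\cD_k$. For $M$ in this heart and $\lambda$ near $\mu^+$, formula \eqref{cone} says that
\begin{equation}\label{two}
b^0_{(\lambda,\sigma)}(M)=\gamma_\sigma(h^0_\lambda M),\qquad b^{-1}_{(\lambda,\sigma)}(M)=\kappa_\sigma(h^0_\lambda M),
\end{equation}
and that the other $b^j_{(\lambda,\sigma)}(M)$ vanish. Let $\cT$ consist of those $M$ for which there is $\rho'>\rho$ with $\gamma_{\rho'}(h^0_\lambda M)=0$ for $\lambda$ near $\mu^+$. Any given short exact sequence is preserved by $h^0_\lambda$ near $\mu^+$, and $\gamma_{\rho'}=0$ means that $\partial_{\rho'}$ is onto. So $\cT$ is closed under quotients and extensions, and we get a torsion pair $(\cT,\cP)$. By \eqref{two}, $\cT[-1]\subset\cA_k((\mu,\rho)^+)$.

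Let $M\in\cP$. Choose $\mu'>\mu$ such that $h_\nu(M_0)$ and $h_\nu(M_1)$ are concentrated in degree zero for $\mu\le\nu\le\mu'$. We claim that
\[ \kappa_\rho(h^0_\nu M)=0\qquad\text{whenever }\mu<\nu\le\mu' . \]
Otherwise $\kappa_{\rho'}(h^0_\nu M)>0$ for some such $\nu$ and some $\rho'>\rho$. By the choice of $\mu'$, we may also regard $M$ as an object of the Artinian category $\Kr(\cA(\nu^-))$. Lemma \ref{hall}(a), with $\Psi=h^0_\nu$, shows that $M$ has a subobject $B$ in this category with $\chi_{\rho'}(B)<0$. Choose $B$ minimal. Then every nonzero quotient of $B$ has $\chi_{\rho'}<0$, so $\gamma_{\rho'}(B)=0$. The smallest subobjects of $B_0$ and $B_1$ with null quotient form a subrepresentation with the same $\chi_{\rho'}$. By minimality, $B_0$ and $B_1$ have no nonzero null quotients.

For $\lambda\le\nu$ the functor $h^0_\lambda$ is right exact on $\cA(\nu^-)$, by Lemma \ref{weights}(b). So Lemma \ref{hall}(b) gives
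\[ \gamma_{\rho'}(h^0_\lambda B)=0\qquad\text{for all }\lambda\le\nu . \]
Now return to the t-structure with heart $\cA(\mu^+)$. By Lemmas \ref{weights}(b) and \ref{chain}, $B_0$ and $B_1$ lie in degrees $\le0$. Hence the nonzero map $B\to M$ in $\Kr(\cD_{k-1})$ factors through the componentwise truncation $H^0B\in\Kr(\cA(\mu^+))$. Near $\mu^+$ we have $h^0_\lambda(H^0B)\cong h^0_\lambda B$, so $H^0B\in\cT$. This contradicts $M\in\cP$, and proves the claim.

By \eqref{two}, $b^{-1}_{(\nu,\sigma)}(M)=0$ for $\mu<\nu\le\mu'$ and $\sigma\geq\rho$. Continuity, used in one coordinate at a time, extends this to $\mu\le\nu\le\mu'$. Thus $\cP\subset\cA_k((\mu,\rho)^+)$. The tilted heart is therefore contained in $\cA_k((\mu,\rho)^+)$, and Lemma \ref{chain} finishes this case.

\emph{The sign $-$.} We work in the Artinian heart $\Kr(\cA(\mu^-))$, where \eqref{two} holds near $\mu^-$. Let $\cP$ consist of those $M$ for which there is $\rho'<\rho$ with $\kappa_{\rho'}(h^0_\lambda M)=0$ near $\mu^-$. This class is closed under subobjects and extensions, so it belongs to a torsion pair $(\cT,\cP)$. By \eqref{two}, $\cP\subset\cA_k((\mu,\rho)^-)$.

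Let $M\in\cT$. For all $\nu<\mu$ close enough to $\mu$, it also lies in the Noetherian category $\Kr(\cA(\nu^+))$. Suppose $\gamma_\rho(h^0_\nu M)>0$ for such a $\nu$. Then $\gamma_{\rho'}(h^0_\nu M)>0$ for some $\rho'<\rho$. By Lemma \ref{hall}(b), $M$ has a quotient $B$ in this category with $\chi_{\rho'}(B)>0$. Choose one with maximal kernel. Then $\kappa_{\rho'}(B)=0$, and $B_0,B_1$ have no nonzero null subobjects. Lemmas \ref{weights}(b) and \ref{hall}(a) give $\kappa_{\rho'}(h^0_\lambda B)=0$ for all $\lambda\geq\nu$. For the t-structure with heart $\cA(\mu^-)$, the components of $B$ lie in degrees $\geq0$. So the nonzero map $M\to B$ factors through $H^0B\in\cP$, a contradiction. As before, \eqref{two} and continuity give $\cT[-1]\subset\cA_k((\mu,\rho)^-)$, and Lemma \ref{chain} applies to the tilted heart.
\end{proof}

\section{Virtually special groups and good groups}

A group is \emph{special} if it is the fundamental group of a special cube complex, which need not be compact. Haglund and Wise showed that such a group embeds in a right-angled Artin group, possibly of infinite rank \cite{HW}.

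\begin{proof}[Proof of Theorem \ref{special}]
Finite groups satisfy the conjecture, so Theorem \ref{main} with $N=1$ and $K=\BC$ proves it for all groups in $\cF$. A group with a finite index subgroup in $\cF$ lies in $\cF$, as one sees by passing to the normal core. It remains to recall why a right-angled Artin group $A_\Gamma$ lies in $\cF$. By closure under directed unions we may take $\Gamma$ finite. If $s$ is a vertex, then $A_\Gamma$ is an HNN extension of $A_{\Gamma-s}$. The kernel of the retraction $A_\Gamma\to A_{\Gamma-s}$ acts freely on the Bass--Serre tree, so it is free. By induction $A_\Gamma$ is poly-free.
\end{proof}

Finitely generated Coxeter groups are virtually special \cite{HW2}. Also, for a torsion-free group the conjecture over $\BC$ implies that the complex group algebra embeds in a division ring \cite{Li}. We obtain:

\begin{Corollary}
Every subgroup of a Coxeter group satisfies the Strong Atiyah conjecture. If $G$ is torsion-free and virtually special, or more generally torsion-free and in $\cF$, then $\BC G$ embeds in a division ring.
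\end{Corollary}

Recall that $H$ is \emph{good} if the map to its profinite completion $\hat H$ induces an isomorphism on cohomology for all finite coefficient modules. For Theorem \ref{good} we follow Schreve's argument, using Corollary \ref{lifting} in place of the extension theorem for elementary amenable quotients. We need his profinite version of a theorem of Linnell and Schick.

\begin{Theorem}[{\cite[Theorem 4.2]{Sch}}]\label{split}
Let $1\to H\to G\to Q\to1$ be exact, where $Q$ is a finite $p$-group and $H$ is good with a finite classifying space. If $\hat G\to Q$ has a section, then so does $G\to Q$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{good}]
By Theorem \ref{main} we may assume $Q$ is finite. Let $G_p$ be the preimage of a Sylow $p$-subgroup. If every $G_p$ satisfies the conjecture, then $G$ is $[G:G_p]\lcm(G_p)$-integral for every prime $p$, and the greatest common divisor of these numbers divides $\lcm G$. So we may assume $Q$ is a $p$-group.

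Let $H_i$ be the intersection of the subgroups of index at most $i$ in $H$. By hypothesis $H_i$ contains a normal subgroup $U_i$ of $H$ with $H/U_i$ torsion-free and in $\cF$. This property of $U_i$ is preserved by finite intersections. So we may assume that the $U_i$ are normal in $G$ and decreasing. The set of subgroups of $Q$ which lift to $G/U_i$ decreases with $i$. Fix $i$ beyond the point where it stabilizes.

A finite subgroup $P\le G/U_i$ maps isomorphically to a subgroup $Q_0\le Q$. Let $G_0$ be the preimage of $Q_0$ in $G$. By the choice of $i$, the group $Q_0$ lifts to every $G_0/U_j$, and hence to every $G_0/H_j$. An inverse limit of nonempty finite sets is nonempty, so $Q_0$ lifts to $\hat G_0$. By Theorem \ref{split} it lifts to $G_0$, and so $|P|$ divides $\lcm G$.

The preimage of $P$ in $G$ contains $U_i$ with index $|P|$, and $U_i\le H$ is $1$-integral. So this preimage is $(\lcm G)$-integral. Since $G/U_i\in\cF$, Corollary \ref{lifting} completes the proof.
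\end{proof}

\section{A twisted fibre product}

We finish with an example separating Theorem \ref{special} from the earlier results. Let $\cK$ be the smallest class which contains the finite and the locally indicable groups, is closed under subgroups and directed unions, and contains a group $G$ in each of the following cases:
\begin{enumerate}[(i)]
\item $G$ maps to an amenable group, and the preimages of finite subgroups lie in $\cK$;
\item $G$ acts on a tree without inversions, with vertex stabilizers in $\cK$.
\end{enumerate}
This class contains $\cT_{\mathcal{VLI}}$. It also contains the torsion-free virtually cocompact special groups, because the proof in \cite{Sch} gives each of them a torsion-free elementary amenable quotient with special, hence locally indicable, kernel.

\begin{Theorem}\label{example}
There is a finitely generated torsion-free virtually special group which does not lie in $\cK$ and is not residually torsion-free amenable.
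\end{Theorem}

Thompson's group $T$ is finitely presented and simple, contains a nonabelian free group, and has $H_2(T;\BZ)\cong\BZ^2$ \cite{CFP,GS}. It has Serre's property FA \cite{Fa}. An involution of $T$ exchanges two arcs with dyadic endpoints, so it is conjugate to the half turn.

Let $P$ be the universal central extension of $T$, with centre $Z\cong\BZ^2$. It is finitely presented, $H_1(P)=H_2(P)=0$, and all its central extensions split. An amenable quotient of $P$ is generated by the image of $Z$, so it is trivial. If $P$ acts on a tree, then $Z$ contains no hyperbolic element, since otherwise $P$ would act nontrivially on its axis. So $Z$ fixes a subtree, on which $T$ acts. Thus $P$ has property FA. The elements of $Z$ which are squares in $P$ lie in at most two cosets of $2Z$, so we can fix $z\in Z$ which is not a square in $P$.

For a finitely generated free group $F$ with a surjection $\phi\colon F\to P$, define
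\[ G(F)=\{(a,b)\sigma^\epsilon\in F\wr S_2:\ \epsilon\in\{0,1\},\ \phi(a)=z^\epsilon\phi(b)\}, \]
where $\sigma$ is the flip. This is a subgroup because $z$ is central. The elements with $\epsilon=0$ form the fibre product $H=F\times_PF$, of index two. It is a subgroup of $F\times F$, hence special, and it is finitely generated because $P$ is finitely presented. An element $(a,b)\sigma$ has square $(ab,ba)$, and $\phi(ab)=z\phi(b)^2\neq1$. So $G(F)$ is torsion-free. Put $N=\ker\phi$.

The next lemma adapts the fibre product argument of Platonov and Tavgen$'$ \cite{PT}.

\begin{Lemma}\label{amenable}
Let $\psi$ be a map from $G(F)$ to an amenable group. There is a finitely generated $F_1\le F$ with $\phi(F_1)=P$ such that $\psi(G(F_1))$ has order at most two.
\end{Lemma}

\begin{proof}
The groups $A_1=\psi(N\times1)$ and $A_2=\psi(1\times N)$ commute. Since $\psi(H)/A_1A_2$ is an amenable quotient of $P$, we have $\psi(H)=A_1A_2$. Hence
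\[ \{(f,a)\in F\times A_1:\ \psi(f,f)\in aA_2\} \]
is a central extension of $F$. It contains $\{(x,\psi(x,1)):x\in N\}$ as a normal subgroup, and the quotient is a central extension of $P$. A splitting of the latter gives a homomorphism $\psi_1\colon F\to A_1$ which extends $x\mapsto\psi(x,1)$ and satisfies $\psi(f,f)\in\psi_1(f)A_2$. Then $\psi_2(f)=\psi_1(f)^{-1}\psi(f,f)$ is a homomorphism to $A_2$, and $\psi(a,b)=\psi_1(a)\psi_2(b)$ on $H$. The quotient of $F$ by $\ker\psi_1\cap\ker\psi_2$ is amenable, so this intersection maps onto $P$. Choose $F_1$ inside it.
\end{proof}

\begin{Lemma}\label{indicable}
The group $G(F)$ is not locally indicable.
\end{Lemma}

\begin{proof}
Let $G'$ consist of the elements $(a,b)\sigma^\epsilon\in G(F)$ with $ab\in[F,F]$, and put $M=N\cap[F,F]$. As $P$ is perfect, $F/M\cong P\times F^{\rm ab}$, and $G'$ contains an element $g=(c,1)\sigma$. The group $G'\cap H$ is a fibre product of two copies of $F$ over $P\times F^{\rm ab}$, so $G'$ is finitely generated.

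Let $\eta\colon G'\to\BZ$ be a homomorphism. For $x\in M$ put $\omega(x)=\eta(x,1)=\eta(1,x)$. This function is invariant under conjugation by $F$. By the Hopf and K\"unneth formulas,
\[ M/[F,M]\cong H_2(P\times F^{\rm ab})\cong [F,F]/[F,[F,F]]. \]
So this group is generated by the $[x,y]$ with $x,y\in N$, and in it $[x,y]=[x^{-1},y^{-1}]$. Applying $\eta$ to the commutator of $(x,x^{-1})$ and $(y,y^{-1})$ gives $2\omega([x,y])=0$. Thus $\eta$ kills $M\times M$, and on $G'\cap H$ it factors through $P\times F^{\rm ab}$. Since $P$ is perfect and $g$ inverts $F^{\rm ab}$, we get $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Consider the class of groups which contain no copy of any $G(F)$. It contains the finite groups, and the locally indicable groups by Lemma \ref{indicable}. It is closed under subgroups and directed unions, and under (i) by Lemma \ref{amenable}. To see that it contains $\cK$, it remains to show that whenever $G(F)$ acts on a tree without inversions, some $G(F_1)$ fixes a vertex.

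Suppose $N\times1$ contains a hyperbolic element. Then so does its conjugate $1\times N$. These subgroups commute, so all their hyperbolic elements share one axis, which $G(F)$ preserves. Apply Lemma \ref{amenable} to the action on this line. Otherwise all elements of $N\times N$ are elliptic, so $N\times N$ fixes a vertex or a unique end. In the first case $G(F)/(N\times N)$ acts on the fixed subtree. It contains $P$ with index two, so it fixes a vertex. In the second case $G(F)$ fixes the end. By Lemma \ref{amenable} the associated translation map to $\BZ$ kills some $G(F_1)$. This finitely generated group consists of elliptic elements, so it fixes a vertex. Hence $G(F)\notin\cK$.

Finally, by Lemma \ref{amenable} any map from $G(F)$ to a torsion-free amenable group kills an element outside $H$. The commuting subgroups $N\times1$ and $1\times N$ then have the same image, so the map kills the nontrivial group $[N,N]\times1$.
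\end{proof}

By Theorem \ref{special}, the groups $G(F)$ nevertheless satisfy the Strong Atiyah conjecture.

\end{document}
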